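\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\fR{\mathbf{R}}
\newcommand\bN{\mathbb{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\ep{\varepsilon}
\newcommand\loc{\mathrm{loc}}

\begin{document}

\title[Degenerate equations with drift]{On the optimal gain of derivatives for degenerate second order equations with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35H20, 35J70, 35K65, 35B65}
\keywords{Nonnegative characteristic form, subelliptic estimates, control distance, maximal $L_p$-regularity}

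\begin{abstract}
We consider the equation
$$
Lu:=D_i(a^{ij}D_ju)+b^iD_iu+cu=f
$$
with smooth real coefficients and $(a^{ij})\geq0$. The operator need not be self-adjoint, and its principal part need not be a sum of squares of vector fields. Let $\varrho$ be the control distance in which $(a^{ij})$ has weight one and the drift $b$ has weight two.

We prove that, for any $\ep\in(0,2]$, $p\in(1,\infty)$ and $s\in\fR$,
$$
f\in H^s_{p,\loc}\quad\Longrightarrow\quad u\in H^{s+\ep}_{p,\loc},
$$
provided that $\varrho(x,y)\leq N|x-y|^{\ep/2}$ locally. The same holds in H\"older--Zygmund spaces, and the condition on $\varrho$ is necessary. Thus the Fefferman--Phong characterization of subellipticity extends, with no loss in the exponent, to arbitrary drifts and to all $p$. We also show that if $L$ has any positive gain and $f\in L_{p,\loc}$, then $D_i(a^{ij}D_ju)$ and $b^iD_iu$ separately belong to $L_{p,\loc}$.
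\end{abstract}

\maketitle

\section{introduction}

How much smoother than $f$ is a solution of
\begin{equation}\label{main eqn}
Lu:=D_i(a^{ij}(x)D_ju)+b^i(x)D_iu+c(x)u=f,\qquad (a^{ij})\geq0\,?
\end{equation}
This question goes back to H\"ormander \cite{H67}, who treated the operators $\sum Y_k^2+b^iD_i$. Since a smooth nonnegative matrix is in general not a sum of squares of smooth vector fields, his theorem does not cover \eqref{main eqn}. Oleinik and Radkevich \cite{OR} showed that a bracket condition still yields some positive gain of derivatives in $L_2$, but their exponent is not the best one.

The best exponent is understood in two classes. For H\"ormander's operators, Rothschild and Stein \cite{RS} obtained the sharp estimates in $L_p$ and in H\"older spaces; see also \cite{NSW,BB,St}. For formally self-adjoint operators, Fefferman and Phong \cite{FP} characterized the $L_2$ gain by the size of the subunit balls, and Fefferman and S\'anchez-Calle \cite{FS} estimated the fundamental solution; see the surveys \cite{F,JS}. Sharp $L_2$ estimates in terms of brackets of pseudo-differential operators are given in \cite{BCN}. The $L_p$ theory in the first class uses the vector fields $Y_k$. The theory in the second class uses the form $\int a^{ij}D_iuD_ju\,dx$, which does not see the drift. For equations of parabolic or Kolmogorov type, however, the drift is responsible for the regularity in some directions.

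In this article we determine the gain for every operator \eqref{main eqn} with smooth real coefficients. Let $\varrho$ be the control distance of Definition \ref{def dist}. We prove that
\begin{equation}\label{intro est}
\|u\|_{H^{\ep}_p}\leq N\left(\|Lu\|_{L_p}+\|u\|_{L_p}\right)
\end{equation}
holds locally if and only if
\begin{equation}\label{intro geo}
\varrho(x,y)\leq N|x-y|^{\ep/2}
\end{equation}
holds locally. The exponent $p\in(1,\infty)$ is arbitrary, and the same condition governs Sobolev spaces of every order and H\"older spaces. We also obtain the maximal $L_p$ estimates of Rothschild--Stein type for all these operators. For a general matrix $(a^{ij})$ and a general drift we have not found a proof of this equivalence in the literature, even for $p=2$.

Part of our argument draws on the paper \cite{KK} of I. Kim and K.-H. Kim, where $a^{ij}=a^{ij}(t)\geq\delta(t)I\geq0$. They add a small multiple of the identity and rescale by the intrinsic clock $\int_0^t\delta(s)ds$, so that the equation becomes nondegenerate with uniform constants. Following Krylov, they observe that the remaining diffusion acts by averaging and cannot enlarge an $L_p$ norm. They also show that each dyadic frequency is damped after a definite time, and sum these bounds without loss.

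We use analogues of the averaging and the dyadic damping for coefficients depending on $x$. At time scale $\rho^2$ we regularize $(a^{ij})$ and absorb the drift into it, forming the matrix $a+\rho^2b\otimes b+\rho^{2\nu}I$. We make a change of the space variables adapted to this matrix. It is built by the induction on the dimension introduced in \cite{FP,FS}, and we arrange the induction so that it also controls every field dominated by the matrix, in particular the drift. Using such maps to make qualitative estimates uniform is an idea of \cite{NSW}. Then we show that the resolvent, which is an average over the diffusion, damps the frequency $2^i$ after time $2^{-i\ep}$. The summation in $L_p$ uses positivity in the manner of \cite{DR}.

The main results, Theorems \ref{main thm 1} and \ref{main thm 2}, are stated in Section \ref{sec main}. Sections \ref{sec nec} and \ref{sec suf} contain the two halves of the proof of the first one, and Section \ref{sec max} contains the proof of the second.

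The following notation is used throughout.
\begin{itemize}
\item $D_i=\partial/\partial x^i$, and repeated indices are summed. A vector function $Y$ is identified with $Y^iD_i$. For a symmetric matrix $h$ we put $h[\xi]=h^{ij}\xi_i\xi_j$. Its columns are the vector fields $h^{ij}D_j$, $i=1,\dots,d$.
\item $Q_r=(-r,r)^d$ and $Q=Q_1$. The space $C_b^m$ consists of the functions with bounded continuous derivatives up to order $m$.
\item For a diffeomorphism $\Phi$ we write $\Phi^*Y=(D\Phi)^{-1}Y(\Phi)$ and $\Phi^*h=(D\Phi)^{-1}h(\Phi)(D\Phi)^{-T}$. For a differential operator $M$, $(\Phi^*M)(u\circ\Phi)=(Mu)\circ\Phi$.
\item $\Delta_i$, $i\geq0$, are the inhomogeneous Littlewood--Paley operators, with $\sum_i\Delta_i=1$. We put $\Delta_i=0$ for $i<0$ and $\tilde\Delta_i=\Delta_{i-1}+\Delta_i+\Delta_{i+1}$.
\item $\|\cdot\|_p$ is the norm of a function in $L_p$, or of an operator on $L_p$. The constant $N$ may change from one occurrence to the next.
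\end{itemize}

\section{Setting and main results}\label{sec main}

Let $\cO\subset\fR^d$ be open and let $L$ be given by \eqref{main eqn}.

\begin{assumption}\label{co as}
The coefficients $a^{ij},b^i,c$ are real and belong to $C^\infty(\cO)$. The matrix $a=(a^{ij})$ is symmetric and nonnegative.
\end{assumption}

This assumption is in force everywhere below. An operator $a^{ij}D_iD_j+\beta^iD_i+c$ has the form \eqref{main eqn} with $b^i=\beta^i-D_ja^{ij}$. Parabolic operators are included by regarding $t$ as one of the variables.

\begin{definition}\label{def dist}
For $x,y\in\cO$, let $\varrho(x,y)\in[0,\infty]$ be the infimum of the numbers $\rho>0$ for which there is a Lipschitz path $\gamma:[0,1]\to\cO$ from $x$ to $y$ such that, almost everywhere,
\begin{equation}\label{path}
(\gamma'\cdot\xi)^2\leq\rho^2a(\gamma)[\xi]+\rho^4(b(\gamma)\cdot\xi)^2,\qquad\forall\,\xi\in\fR^d.
\end{equation}
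We put $B(x,\rho)=\{y:\varrho(x,y)<\rho\}$. A vector field $Y$ is \emph{subunit} if $(Y\cdot\xi)^2\leq a[\xi]$ for all $\xi$.
\end{definition}

The function $\varrho$ is symmetric. Running two paths one after the other, for times proportional to their parameters, gives the triangle inequality.

We need two classical results. The first is the theorem of Oleinik and Radkevich; see \cite[Chapter II]{OR} or \cite[Section 22.2]{H3}.

\begin{theorem}\label{classic 1}
Suppose that $b$, the columns of $a$, and their iterated commutators span $\fR^d$ at $x_0$. Then there are a neighborhood $U$ of $x_0$ and $\kappa>0$ such that, for all open $V\subset U$, $s\in\fR$ and $u\in\cD'(V)$, the inclusion $Lu\in H^s_{2,\loc}(V)$ implies $u\in H^{s+\kappa}_{2,\loc}(V)$.
\end{theorem}

The second requires no nondegeneracy; see \cite[Section 3.2]{SV}, \cite{GGK} and \cite{OR}.

\begin{theorem}\label{classic 2}
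Let the coefficients belong to $C_b^\infty(\fR^d)$, let $X^x_t$ be the diffusion generated by $L-c$ starting from $x$, and put
$$
T_tf(x)=\mathbb E\Big[f(X^x_t)\exp\int_0^tc(X^x_r)dr\Big].
$$
Then $T_t$ is a positive semigroup with $\|T_t\|_p\leq e^{Nt}$ for $1\leq p\leq\infty$, and its adjoint is the semigroup of $L^*$. For $p<\infty$ it is strongly continuous, and its generator acts as $L$ on a domain containing the Sobolev space $W^2_p$. For each $m\in\bN$, the norms of $T_t$ on $H^m_2$ and on $C^m_b$ are at most $N_me^{N_mt}$.
\end{theorem}

We call $(s,p)$ \emph{admissible} if $1<p<\infty$ and $s\in\fR$, or if $p=\infty$ and $s>0$. In the first case $H^s_p=(1-\Delta)^{-s/2}L_p$. In the second case $H^s_\infty$ stands for the H\"older--Zygmund space. Thus
\begin{equation}\label{LP}
\|u\|_{H^s_p}\approx\Big\|\Big(\sum_i2^{2is}|\Delta_iu|^2\Big)^{1/2}\Big\|_p\quad(p<\infty),\qquad
\|u\|_{H^s_\infty}=\sup_i2^{is}\|\Delta_iu\|_\infty.
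\end{equation}

Our first result identifies the gain of derivatives.

\begin{theorem}\label{main thm 1}
Let $0<\ep\leq2$. The following are equivalent.

(i) For every compact $K\subset\cO$ there is $N$ such that
$$
\varrho(x,y)\leq N|x-y|^{\ep/2}\qquad\text{if }x\in K,\ |x-y|\leq1/N.
$$

(ii) There is an admissible pair $(s,p)$ with $s\geq0$ such that, for every compact $K\subset\cO$,
\begin{equation}\label{main est}
\|u\|_{H^{s+\ep}_p}\leq N(K)\left(\|Lu\|_{H^s_p}+\|u\|_{H^s_p}\right),\qquad\forall\,u\in C_c^\infty(K).
\end{equation}

(iii) For every admissible pair $(s,p)$, every open $V\subset\cO$ and every $u\in\cD'(V)$,
$$
Lu\in H^s_{p,\loc}(V)\quad\Longrightarrow\quad u\in H^{s+\ep}_{p,\loc}(V).
$$
\end{theorem}

\begin{remark}
(i) If $b$ is a bounded multiple of a subunit field, then $\varrho$ is locally equivalent to the distance of \cite{FP}, and the case $p=2$ is their theorem.

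(ii) The distance $\varrho$ decreases when $a$ increases. Hence adding $D_i(h^{ij}D_j)$ with any smooth $h\geq0$ never lowers the gain, in any of the spaces $H^s_p$. This is a variable coefficient counterpart of the principle behind \cite[Lemma 3.1]{KK}.

(iii) The gain is also unchanged when $b$ is multiplied by a smooth function without zeros. In particular $L$ and $L^*$ have the same gain.
\end{remark}

Give weight one to subunit fields and weight two to $b$. If the commutators of weight at most $r$ of $b$ and finitely many smooth subunit fields span $\fR^d$, then $\varrho(x,y)\leq N|x-y|^{1/r}$ locally; see \cite{NSW} and \cite[Chapter 1]{BB}. So the Rothschild--Stein exponent is valid without the sum of squares structure.

\begin{corollary}\label{cor}
Under this bracket condition, (iii) of Theorem \ref{main thm 1} holds with $\ep=2/r$.
\end{corollary}

\begin{example}[Degeneracy in time]
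Let $L=t^{2k}\Delta_x-D_t$ with $k\geq1$. The ball $B(0,\rho)$ has size $\rho^2$ in $t$ and $\rho^{2k+1}$ in $x$, and the other balls are at least as large, up to constants. The optimal gain is $2/\beta$, where $\beta=2k+1$ is the exponent attached to $\delta(t)=t^{2k}$ in \cite{KK}.
\end{example}

\begin{example}[A Kolmogorov operator that is not a sum of squares]
Let $m(y)=y_1^4y_2^2+y_1^2y_2^4+y_3^6-3y_1^2y_2^2y_3^2\geq0$ be Motzkin's form, and
$$
L=\Delta_y+m(y)D_z^2+zD_w,\qquad(y,z,w)\in\fR^3\times\fR\times\fR.
$$
Since $m$ is not a sum of squares of cubic forms, the principal part is not a sum of squares of smooth vector fields near $y=0$. In every ball of radius $\rho$ in the $y$-space we have $\sup m\geq\rho^6/N$. So from any point one can change $y$, $z$, $w$ by amounts of order $\rho$, $\rho^4$, $\rho^6$ at cost $N\rho$, and at the origin one cannot do better. The optimal gain is therefore exactly $1/3$, for every $p$. Corollary \ref{cor}, applied to the columns of $a$, gives only $2/9$.
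\end{example}

Our second result says that each part of $L$ is as regular as $Lu$.

\begin{theorem}\label{main thm 2}
Suppose that (i) of Theorem \ref{main thm 1} holds for some $\ep>0$. Let $k\in\bN$, and let $M$ be a product, of total weight $2k$, of operators of the following kinds:
\begin{itemize}
\item smooth subunit vector fields, of weight one;
\item $b^iD_i$, and $D_i(h^{ij}D_j)$ with $h$ smooth, symmetric and $|h[\xi]|\leq a[\xi]$, of weight two.
\end{itemize}
If $1<p<\infty$, $u\in\cD'(\cO)$ and $L^ku\in L_{p,\loc}$, then $Mu\in L_{p,\loc}$.
\end{theorem}

\section{Proof of Theorem \ref{main thm 1}: necessity}\label{sec nec}

The objects below depend on parameters, one of which is $\rho\in(0,\rho_0]$. The number $\rho_0<1$ is small and will be decreased finitely many times. Constants do not depend on the parameters. A function is \emph{tame} if each of its $C^k_b$ norms is bounded independently of the parameters, and $O(\theta)$ denotes $\theta$ times a tame function.

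We say that $Y$ and $h$ are \emph{dominated} by $g$ if $(Y\cdot\xi)^2\leq Ng[\xi]$ and $|h[\xi]|\leq Ng[\xi]$. A finite system of tame vector fields $Z_j$ on $Q$ is \emph{uniformly generating} if, for some $m$ and $N$,
$$
|\xi|\leq N\sum_{|I|\leq m}|Z_I(w)\cdot\xi|,\qquad\forall\,w\in Q,\ \xi\in\fR^d,
$$
where $Z_I$ are the iterated commutators of length $|I|$. The Leibniz rule gives the following fact.

\smallskip
\noindent(H) Suppose that each field of a uniformly generating system equals, up to $O(\rho)$, a combination with tame coefficients of commutators of bounded length of a second tame system. Then the second system is uniformly generating for small $\rho$.
\smallskip

\begin{lemma}\label{scaling}
Let $\nu\in\bN$, and let $g$ be a tame symmetric matrix function on $Q$ with $g\geq N^{-1}\rho^{2\nu}I$. For small $\rho$ there are a diffeomorphism $\Phi$ of $Q$ onto an open subset of $Q$ with $\Phi(0)=0$, and numbers $\ell\in(0,N\rho]$ and $J>0$, with the following properties.

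(a) $\Phi=O(\rho)$, $(D\Phi)^{-1}=O(1/\ell)$, $|D_d\Phi|\leq N\ell$, and $\log(|\det D\Phi|/J)$ is tame.

(b) If a vector field $Y$ and a symmetric matrix function $h$ are tame and dominated by $g$, then $\rho\Phi^*Y$ and $\rho^2\Phi^*h$ are tame.

(c) The columns of $\rho^2\Phi^*g$ are uniformly generating.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$ we put $\ell=\rho$ and $J=1$, and there is nothing to prove.

\textbf{Step 1} (Dilation). Permute the coordinates so that $\delta^2:=g^{11}(0)=\max_ig^{ii}(0)$. Then $0<\delta\leq N$ and $|g(0)|+|h(0)|+|Y(0)|^2\leq N\delta^2$. A nonnegative tame function satisfies $|D\phi(0)|\leq N\phi(0)^{1/2}$. Applying this to $g[\xi]$ and $(Ng+h)[\xi]$ gives $|Dg(0)|+|Dh(0)|\leq N\delta$. By Taylor's formula,
$$
g_1(y)=\delta^{-2}g(\delta y),\qquad h_1(y)=\delta^{-2}h(\delta y),\qquad Y_1(y)=\delta^{-1}Y(\delta y)
$$
are tame on a fixed cube around the origin. On a smaller fixed cube $g_1^{11}\geq1/2$. Also $g_1\geq N^{-1}\rho^{2\nu}I$.

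\textbf{Step 2} (Straightening). Let $V=(g_1^{11})^{-1}g_1^{1j}D_j$. For a small constant $r$, put
$$
\Psi(z^1,z')=\exp(rz^1V)(0,rz'),\qquad z\in Q.
$$
Then $\Psi$ is a diffeomorphism onto its image, and $\Psi$ and $(D\Psi)^{-1}$ are tame. We have $y^1=rz^1$, and $z'$ is constant along $V$. Hence $\Psi^*g_1$ is block diagonal:
$$
\Psi^*g_1=\begin{pmatrix}e&0\\0&g'\end{pmatrix},\qquad N^{-1}\leq e\leq N,\qquad g'\geq N^{-1}\rho^{2\nu}I.
$$
Write $\Psi^*Y_1=(Y^1,Y')$, and let $h^{11}$, $H=(h^{1j})_{j\geq2}$ and $h'$ be the blocks of $\Psi^*h_1$. All of them are tame. Moreover $Y'$, $h'$ and $H$ are dominated by $g'$. For $H$ this follows by polarization, which gives $(H\cdot\xi')^2\leq Ne\,g'[\xi']$.

\textbf{Step 3} (Averaging). The matrix
$$
\bar g(z')=\int_{-1}^1g'(\rho s,z')\,ds
$$
satisfies the hypotheses in dimension $d-1$. Let $\Phi',\ell',J'$ correspond to it, and define
$$
\Phi(w)=\delta\Psi(\rho w^1,\Phi'(w')),\qquad\ell=\delta\ell',\qquad J=\delta^d\rho J'.
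$$
Since $\ell'\leq N\rho$ and
$$
(D\Phi)^{-1}=\delta^{-1}\begin{pmatrix}\rho^{-1}&0\\0&(D\Phi')^{-1}\end{pmatrix}(D\Psi)^{-1}(\rho w^1,\Phi'),
$$
property (a) follows from the chain rule.

\textbf{Step 4} (Proof of (b)). The components $Y^1$ and $h^{11}$ are only composed with a tame map. So it is enough to show that
\begin{equation}\label{three}
\rho\Phi'^*Y'(\rho s,\cdot),\qquad\rho\Phi'^*H(\rho s,\cdot),\qquad\rho^2\Phi'^*h'(\rho s,\cdot)
\end{equation}
are tame functions of $(s,w')$. For $j\leq n$ we have the elementary inequality
$$
\sup_{(-1,1)}|\phi^{(j)}|\leq N\Big(\int_{-1}^1|\phi|\,ds+\sup_{(-1,1)}|\phi^{(n)}|\Big).
$$
Apply it to $\phi(s)=h'(\rho s,z')[\xi']$ with $n\geq\max(j,2\nu)$. The integral is at most $N\bar g(z')[\xi']$, and $|\phi^{(n)}|\leq N\rho^{2\nu}|\xi'|^2\leq N\bar g(z')[\xi']$. Thus, for each $j$, the matrix $\partial_s^j[h'(\rho s,\cdot)]$ is tame and dominated by $\bar g$, uniformly in $s$. The same is true for $Y'$ and $H$: take $\phi(s)=Y'(\rho s,z')\cdot\xi'$ or $H(\rho s,z')\cdot\xi'$ and use the Cauchy--Schwarz inequality. Now (b) in dimension $d-1$ bounds all $w'$-derivatives of all $s$-derivatives of \eqref{three}.

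\textbf{Step 5} (Proof of (c)). The matrix $\rho^2\Phi^*g$ is block diagonal. Its first column is $Z_1=\tilde eD_1$, where $\tilde e$ and $1/\tilde e$ are tame. Its other columns $Z_2,\dots,Z_d$ are those of $\rho^2\Phi'^*g'(\rho w^1,\cdot)$. The fields $G_j=\int_{-1}^1Z_j\,dw^1$, $j\geq2$, are the columns of $\rho^2\Phi'^*\bar g$. By induction, $D_1,G_2,\dots,G_d$ are uniformly generating on $Q$.

The matrix $\rho^{2\nu}(D_1^{2\nu+1}g')(\rho s,\cdot)$ and its $s$-derivatives are tame and dominated by $\bar g$. Hence $D_1^{2\nu+1}Z_j=O(\rho)$, by (b) in dimension $d-1$. Taylor's formula in $w^1$ gives
$$
G_j=\sum_{i=0}^{2\nu}c_i(w^1)\,(\operatorname{ad}D_1)^iZ_j+O(\rho),\qquad c_i(w^1)=\int_{-1}^1\frac{(s-w^1)^i}{i!}\,ds.
$$
Since $D_1=\tilde e^{-1}Z_1$, (c) follows from (H).
\end{proof}

Now suppose that the coefficients of $L$ belong to $C_b^\infty(\fR^d)$. Fix $\ep\in(0,2]$ and an integer $\nu\geq2/\ep$. For $x\in\fR^d$, apply Lemma \ref{scaling} on the cube $x+Q$ to
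$$
g=a+\rho^2\,b\otimes b+\rho^{2\nu}I.
$$
We obtain maps $\Phi=\Phi_{x,\rho}$ with $\Phi(0)=x$, and numbers $\ell$ and $J$. Both $a$ and $\rho b$ are dominated by $g$, so
$$
\tilde a=\rho^2\Phi^*a\qquad\text{and}\qquad\tilde b=\rho^2\Phi^*b
$$
are tame. With the tame function $\Lambda=\log(|\det D\Phi|/J)$ we have
\begin{equation}\label{P}
P=P_{x,\rho}:=\rho^2\Phi^*L=D_i(\tilde a^{ij}D_j)+(\tilde b^j+\tilde a^{ij}D_i\Lambda)D_j+\rho^2c(\Phi).
\end{equation}
Thus $P$ has tame coefficients.

\begin{lemma}\label{balls}
(i) There is $N_0$ such that $B(x,\rho/N_0)\subset\Phi(Q_{1/2})$.

(ii) Let $K\subset\fR^d$. The estimate $\varrho(x,y)\leq N|x-y|^{\ep/2}$ holds for $x\in K$ and $|x-y|\leq1/N$, with some $N$, if and only if
\begin{equation}\label{width}
\ell\geq N^{-1}\rho^{2/\ep}\qquad\text{for }x\in K\text{ and small }\rho,
\end{equation}
with some $N$.

(iii) Under \eqref{width}, $\tilde b$ and the columns of $\tilde a$ are uniformly generating for $x\in K$. Moreover, for each $\theta\in(0,1]$ there is $\eta\in(0,1/2)$ such that $\Phi(Q_\eta)\subset B(x,\theta\rho)$.
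\end{lemma}

\begin{proof}
(i) Let $\gamma$ start at $x$ and satisfy \eqref{path} with $\rho/N_0$ in place of $\rho$. As long as $\gamma$ stays in $\Phi(Q)$, the path $w=\Phi^{-1}(\gamma)$ satisfies $(w'\cdot\xi)^2\leq N_0^{-2}(\tilde a[\xi]+(\tilde b\cdot\xi)^2)$. For large $N_0$ it cannot leave $Q_{1/2}$.

(iii) By Lemma \ref{scaling}(a) and \eqref{width},
$$
\rho^2\Phi^*g=\tilde a+\tilde b\otimes\tilde b+O(\rho^{2\nu+2}\ell^{-2})=\tilde a+\tilde b\otimes\tilde b+O(\rho^2).
$$
The first assertion follows from Lemma \ref{scaling}(c) and (H).

Next, for each small $\tau>0$ there is $\eta>0$ such that every point of $Q_\eta$ is reached from $0$, in total time less than $\tau$, along integral curves of these fields and their negatives. Otherwise there are a sequence of such systems and unreachable points tending to $0$. A subsequence of the systems converges in $C^\infty$ to a bracket generating one. By the proof of Chow's theorem, some finite composition of flows of the limit system, with total time less than $\tau$, returns from $0$ to $0$ and has rank $d$ as a function of the times. By the inverse function theorem, the same composition for all nearby systems covers a fixed neighborhood of $0$. This is a contradiction.

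Parametrize such a path on $[0,1]$. Since $(\tilde a^{ij}\xi_j)^2\leq N\tilde a[\xi]$, it satisfies $(w'\cdot\xi)^2\leq N\tau^2(\tilde a[\xi]+(\tilde b\cdot\xi)^2)$. If $N\tau^2\leq(\theta/2)^4$, its image under $\Phi$ satisfies \eqref{path} with parameter $\theta\rho/2$.

(ii) Let $y=\Phi(0,\dots,0,3/4)$. Then $|y-x|\leq N\ell$, while $\varrho(x,y)\geq\rho/N_0$ by (i). So the estimate for $\varrho$ implies \eqref{width}. Conversely, since $|(D\Phi)^{-1}|\leq N/\ell$, the set $\Phi(Q_\eta)$ contains the Euclidean ball of radius $\eta\ell/N$ about $x$. By \eqref{width} and (iii), $B(x,\rho)$ contains the Euclidean ball of radius $\rho^{2/\ep}/N$ for all small $\rho$.
\end{proof}

We can now prove the implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) of Theorem \ref{main thm 1}. The first follows, with $s=0$ and $p=2$, from the closed graph theorem.

Assume (ii), and let $K\subset\cO$ be compact. Multiplying the coefficients by a nonnegative cutoff function equal to one near $K$, we may suppose that they belong to $C_b^\infty(\fR^d)$. This affects neither $B(x,\rho)$ nor $L$ on $\Phi(Q)$, for $x\in K$ and small $\rho$. Fix a nonzero $\phi\in C_c^\infty(Q)$ and put $u=\phi\circ\Phi^{-1}$. By Lemma \ref{scaling}(a) and \eqref{P},
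\begin{equation}\label{test}
\|D^\alpha u\|_p+\rho^2\|D^\alpha Lu\|_p\leq N\ell^{-|\alpha|}J^{1/p},\qquad\|Du\|_p\geq N^{-1}\ell^{-1}J^{1/p}.
\end{equation}
The second inequality comes from $D_d\phi=Du(\Phi)\cdot D_d\Phi$. By interpolation, the right side of \eqref{main est} is at most $N\rho^{-2}\ell^{-s}J^{1/p}$.

To bound the left side from below, split $Du=\sum_iD\Delta_iu$ into the ranges $2^i\ell\leq\eta$, $2^i\ell\geq1/\eta$, and the rest. In the first two ranges use the bounds \eqref{test} for $u$ and $D^2u$, respectively. This gives
$$
\|Du\|_p\leq N\eta\,\ell^{-1}J^{1/p}+N(\eta)\,\ell^{s+\ep-1}\|u\|_{H^{s+\ep}_p}.
$$
For small $\eta$ we get $\|u\|_{H^{s+\ep}_p}\geq N^{-1}\ell^{-s-\ep}J^{1/p}$. Therefore $\ell^{-\ep}\leq N\rho^{-2}$, which is \eqref{width}. By Lemma \ref{balls}(ii), (i) holds. \qed

\section{Proof of Theorem \ref{main thm 1}: sufficiency}\label{sec suf}

Assume (i). The assertion (iii) is local, so we may modify $L$ outside a relatively compact open set $U\subset\cO$. Take $\chi,\chi_1\in C_c^\infty(\cO;[0,1])$ with $\chi_1=1$ on $U$ and $\chi=1$ near the support of $\chi_1$. Replace $a,b,c$ by
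$$
\chi a+(1-\chi_1)I,\qquad\chi b,\qquad\chi c.
$$
Near the support of $\chi_1$ the small balls do not shrink, and elsewhere the new matrix is at least $I$. Thus the coefficients now belong to $C_b^\infty(\fR^d)$, and \eqref{width} holds with $K=\fR^d$. By Lemma \ref{balls}(iii) and (H), the columns of $\tilde a$ and the drift in \eqref{P} are uniformly generating. In particular, by Theorem \ref{classic 1}, $L-\lambda$ is hypoelliptic for every real $\lambda$.

Let $N_0$ be as in Lemma \ref{balls}(i). Applying that lemma at the scale $2N_0\rho$ gives, for small $\rho$ and a fixed $\eta$,
$$
\Phi_{x,2N_0\rho}(Q_\eta)\subset B(x,\rho)\subset B(x,2\rho)\subset\Phi_{x,2N_0\rho}(Q).
$$
Hence $|B(x,2\rho)|\leq N|B(x,\rho)|$. Using the same lemma at the scale $\rho$, we get $J\approx|B(x,\rho)|$. Define
$$
\cA_\rho f(x)=\frac1{|B(x,\rho)|}\int_{B(x,\rho)}f(y)\,dy.
$$
After decreasing $\rho_0$, the doubling property shows that $\cA_\rho^*|f|\leq N\cA_\rho|f|$ and $\|\cA_\rho\|_p\leq N$ for $1\leq p\leq\infty$. By Vitali's covering lemma, $f\mapsto\sup_{\rho\leq\rho_0}\cA_\rho|f|$ is bounded on $L_p$ for $p>1$.

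We first make Theorem \ref{classic 1} uniform over the operators \eqref{P}.

\begin{lemma}\label{uniform}
For $k\in\bN$ and $\eta\in(0,1/2)$ there are $n$ and $N$, independent of $x$ and $\rho$, such that
$$
\sum_{|\alpha|\leq k}|D^\alpha v(0)|\leq N\sum_{j=0}^n\|P_{x,\rho}^jv\|_{L_1(Q_\eta)},\qquad\forall\,v\in C^\infty(Q).
$$
\end{lemma}

\begin{proof}
If not, there are operators $P_i$ in the family and functions $v_i$ such that
$$
\sum_{|\alpha|\leq k}|D^\alpha v_i(0)|=1,\qquad\sum_{j\leq i}\|P_i^jv_i\|_{L_1(Q_\eta)}\leq2^{-i^2}.
$$
These relations survive passing to a subsequence and renumbering. So we may assume that the coefficients of $P_i$ are within $2^{-i^2}$, in $C^i_b(Q_{1/2})$, of those of a smooth operator $P_\infty$. This operator satisfies the bracket condition of Theorem \ref{classic 1}. Take $\zeta\in C_c^\infty((3/4,3/2);[0,1])$ equal to one near $1$, and put
$$
\mathbf P=D_\tau^2+P_\infty+\sum_i\zeta(2^i\tau)(P_i-P_\infty)\qquad\text{on }Q_{1/2}\times\fR.
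$$
The summands have disjoint supports. Hence $\mathbf P$ satisfies Assumption \ref{co as}, and it satisfies the bracket condition at the origin.

Let $W\subset Q_\eta\times\fR$ be a small neighborhood of the origin. Since $L_1\subset H_2^{-d-1}$, repeated use of Theorem \ref{classic 1} and Sobolev embedding gives $n$ such that $\mathbf P^jF\in L_1(W)$, $0\leq j\leq n$, implies $F\in C^k(W)$. By the closed graph theorem, for $W'\Subset W$ containing the origin,
$$
\|F\|_{C_b^k(W')}\leq N\sum_{j\leq n}\|\mathbf P^jF\|_{L_1(W)}.
$$
Take $F=v_i(w)\zeta_1(2^i\tau)$, where $\zeta_1$ is smooth, $\zeta_1(1)=1$, and $\zeta=1$ near the support of $\zeta_1$. There $\mathbf P=D_\tau^2+P_i$. For large $i$ we get $1\leq N2^{2ni-i^2}$, which is impossible.
\end{proof}

We say that a differential operator $M$ with coefficients in $C_b^\infty$ has \emph{weight} $\sigma$ if $\rho^\sigma\Phi_{x,\rho}^*M$ has tame coefficients. Weights add under composition. They are preserved by taking formal adjoints, because $\Lambda$ is tame. The operator $L$ has weight $2$. By Lemma \ref{scaling}(a) and \eqref{width}, $D_i$ has weight $2/\ep$.

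Apply Lemma \ref{uniform} to $v=u\circ\Phi$, with $\eta$ such that $\Phi(Q_\eta)\subset B(x,\rho)$. For $M$ of weight $\sigma$ and smooth $u$, we obtain
\begin{equation}\label{pointwise}
|Mu|\leq N\rho^{-\sigma}\sum_{j\leq n_0}\cA_\rho|(\rho^2L)^ju|,\qquad n_0=n_0(M).
\end{equation}

Let $m\geq2$ be an integer, to be chosen later, and put $A=\lambda-L$. By Theorem \ref{classic 2} and duality, we can fix $\lambda$ so large that $e^{-tA}=e^{-\lambda t}T_t$ has norm at most $e^{-t}$ on every $L_p$, and is uniformly bounded on $H_2^{\pm2m}$ and $C_b^{2m}$. Define
$$
R_t=(1+tA)^{-1}=\int_0^\infty e^{-\tau}e^{-\tau tA}\,d\tau,\qquad t>0.
$$
These are positive operators, and $\|R_t\|_p\leq(1+t)^{-1}$. For $n\geq2$,
\begin{equation}\label{inverse}
R_t^n=\int_0^\infty\frac{\tau^{n-1}e^{-\tau}}{(n-1)!}e^{-\tau tA}\,d\tau,\qquad A^{-1}=(n-1)\int_0^\infty R_t^n\,dt.
\end{equation}

We call a family of operators \emph{$\ell_2$-bounded} if, for every $q\in(1,\infty)$ and any choice of members $S_j$, the map $(f_j)\mapsto(S_jf_j)$ is bounded on $L_q(\ell_2)$, uniformly in the choice. The property passes to sums, products, adjoints and finite unions.

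A family of positive operators is $\ell_2$-bounded if its maximal operator, and that of the adjoint family, are bounded on each $L_q$. Indeed, the above map is then bounded on $L_q(\ell_\infty)$ and, by duality, on $L_q(\ell_1)$, and we interpolate. This applies to $\{\cA_\rho\}$. It applies to $\{R_t\}$ by the Hopf--Dunford--Schwartz maximal ergodic theorem \cite[Section VIII.7]{DS}, since $R_t$ is an average of ergodic means of a semigroup contracting $L_1$ and $L_\infty$. The family $\{\Delta_i\}$ is $\ell_2$-bounded too, by the Fefferman--Stein inequality.

\begin{lemma}\label{resolvent}
Let $M$ have weight $\sigma$, let $\mu\geq0$, and put $\rho=\min(\sqrt t,\rho_0)$. The following hold for all sufficiently large $n$.

(i) For $1\leq p\leq\infty$ and $f\in L_p$, with $f$ smooth if $p=\infty$,
$$
\|MR_t^nf\|_p\leq N\rho^{-\sigma}(1+t)^{-\mu}\|f\|_p.
$$

(ii) If $\sigma=2k$ with $k\in\bN$, then $\{t^kMR_t^n:t>0\}$ is $\ell_2$-bounded.

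The same is true with $L^*$ in place of $L$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth. Then $R_t^nf$ is smooth, by hypoellipticity. Since $\rho^2L=\rho^2\lambda-(\rho^2/t)\,tA$ and $tAR_t=1-R_t$, the operator $(\rho^2L)^jR_t^{n_0}$, $j\leq n_0$, is a polynomial in $R_t$ with bounded coefficients. Thus \eqref{pointwise} gives
$$
\rho^\sigma|MR_t^{n_0}f|\leq N\cA_\rho\sum_{j\leq n_0}R_t^j|f|.
$$
So the family $\rho^\sigma MR_t^{n_0}$ is uniformly bounded on $L_p$ and is $\ell_2$-bounded. Multiplying by $R_t^{n-n_0}$ we get (i), and also (ii) for $t\leq\rho_0^2$. For $t>\rho_0^2$ we write $t^kMR_t^n=MR_t^{n-k}(tR_t)^k$ and note that $tR_t=A^{-1}(1-R_t)$ is $\ell_2$-bounded. Finally, $L^*$ has matrix $a$ and drift $-b$, so it has the same balls and the same maps $\Phi$.
\end{proof}

The next lemma takes the place of the dyadic kernel estimate \cite[Lemma 4.1]{KK}.

\begin{lemma}\label{dyadic}
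For large $n$, the operators $\Theta_{il}(t)=\Delta_iR_t^n\Delta_l$ satisfy
\begin{align}
\|\Theta_{il}(t)\|_2&\leq N2^{-m|i-l|}(1+2^{i\ep}t)^{-m},\label{L2}\\
\|\Theta_{il}(t)\|_\infty&\leq N2^{-m\max(i-l,0)}(1+2^{i\ep}t)^{-m}.\label{Linf}
\end{align}
\end{lemma}

\begin{proof}
Take an integer $k\geq2m\ep$. Apply Lemma \ref{resolvent}(i) to the identity and to $D^\alpha$, $|\alpha|=k$, which has weight $2k/\ep$. By Bernstein's inequality, for $p=2$ and $p=\infty$,
$$
\|\Theta_{il}(t)\|_p\leq N\min\big(1,(2^i\rho^{2/\ep})^{-k}\big)(1+t)^{-2m}\leq N(1+2^{i\ep}t)^{-2m}.
$$
In the last step we used $\rho^2(1+t)\geq\rho_0^2t$. On the other hand, by \eqref{inverse}, $R_t^n$ is uniformly bounded on $H_2^{\pm2m}$ and $C_b^{2m}$. This gives $\|\Theta_{il}(t)\|_2\leq N2^{-2m|i-l|}$ and $\|\Theta_{il}(t)\|_\infty\leq N2^{-2m\max(i-l,0)}$. Take geometric means.
\end{proof}

\begin{lemma}\label{global}
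Let $(s,p)$ be admissible. If $m$, and with it $\lambda$, is large enough, then $A^{-1}$ is bounded from $H^s_p$ to $H^{s+\ep}_p$.
\end{lemma}

\begin{proof}
For $p<\infty$ it is enough to consider Schwartz functions $f$. Put $f_l=2^{ls}\tilde\Delta_lf$. By \eqref{inverse}, with $t=2^{-i\ep}\tau$,
\begin{equation}\label{sum}
2^{i(s+\ep)}\Delta_iA^{-1}f=(n-1)\sum_{k\in\mathbb Z}2^{ks}\int_0^\infty\Theta_{i,i-k}(2^{-i\ep}\tau)f_{i-k}\,d\tau.
\end{equation}
If $p=\infty$ and $m>s>0$, then by \eqref{Linf} the right side is bounded by
$$
N\sum_k2^{ks-m\max(k,0)}\sup_l\|f_l\|_\infty\leq N\|f\|_{H^s_\infty}.
$$

Let $p<\infty$. Choose $q\in(1,\infty)$ and $\theta\in(0,1]$ with $1/p=\theta/2+(1-\theta)/q$. For fixed $k$ and $\tau$ consider the map
$$
(h_i)\mapsto\big(\Theta_{i,i-k}(2^{-i\ep}\tau)h_i\big).
$$
Its norm on $L_2(\ell_2)$ is at most $N2^{-m|k|}(1+\tau)^{-m}$, by \eqref{L2}. Its norm on $L_q(\ell_2)$ is at most $N$, because $\{\Delta_i\}$ and $\{R_t\}$ are $\ell_2$-bounded. Hence its norm on $L_p(\ell_2)$ is at most $N2^{-m\theta|k|}(1+\tau)^{-m\theta}$. If $m\theta>|s|+1$, we can integrate and sum in \eqref{sum}, and \eqref{LP} finishes the proof.
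\end{proof}

It remains to localize. Let $V\subset U$ be open, $u\in\cD'(V)$ and $Lu\in H^s_{p,\loc}(V)$. Suppose that $u\in H^\sigma_{p,\loc}(V)$ for an admissible pair $(\sigma,p)$ with $\sigma\leq s$. For $\zeta\in C_c^\infty(V)$, Lemma \ref{global} gives
$$
v:=A^{-1}(\zeta Au)\in H^{\sigma+\ep}_p.
$$
In the interior of $\{\zeta=1\}$ we have $A(u-v)=0$, so $u-v$ is smooth there. Hence $u\in H^{\sigma+\ep}_{p,\loc}(V)$.

If $p<\infty$, then on any relatively compact part of $V$ we can start from $\sigma=s-j\ep$ with $j$ large, and iterate up to $H^{s+\ep}_p$. If $p=\infty$, then $Lu\in H^{s-\ep/2}_{q,\loc}$ for all $q\in(1,\infty)$. So $u\in H^{s+\ep/2}_{q,\loc}\subset H^s_{\infty,\loc}$ for large $q$, and one more step gives $u\in H^{s+\ep}_{\infty,\loc}$. This proves (iii) and completes the proof of Theorem \ref{main thm 1}. \qed

\section{Proof of Theorem \ref{main thm 2}}\label{sec max}

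We keep the modified operator and the notation of Section \ref{sec suf}. We multiply the subunit fields and the matrices $h$ occurring in $M$ by $\chi_1$, which does not change $M$ on $U$. They are then dominated by $g$. By Lemma \ref{scaling}(b) and the computation \eqref{P}, $M$ has weight $2k$ in the sense of Section \ref{sec suf}.

The following almost orthogonality argument is of the kind used in \cite{KKW}.

\begin{lemma}\label{maximal}
If $M$ has weight $2k$ and $1<p<\infty$, then $MA^{-k}$ is bounded on $L_p$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. Take $n>k$ large and put $\psi_t=(tA)^kR_t^n$. Since $A$ is sectorial and invertible, for a constant $c_0$ we have
\begin{equation}\label{calderon}
f=c_0\int_0^\infty\psi_t^2f\,\frac{dt}t,\qquad f\in L_p,
\end{equation}
as an improper integral. The same holds for the adjoints.

The negative generator of a positive strongly continuous contraction semigroup on $L_p$ has a bounded $H^\infty$-calculus on every sector of half-angle greater than $\pi/2$; see \cite{Du} or \cite[Section 10.7]{HNVW}. The functions $\sum_j\pm(2^j\theta z)^k(1+2^j\theta z)^{-n}$ are bounded on $|\arg z|<3\pi/4$, uniformly in $\theta>0$ and in the signs. By Khintchine's inequality, with $p'=p/(p-1)$,
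\begin{equation}\label{square}
\Big\|\Big(\sum_{j\in\mathbb Z}|\psi_{2^j\theta}f|^2\Big)^{1/2}\Big\|_p\leq N\|f\|_p,\qquad
\Big\|\Big(\sum_{j\in\mathbb Z}|\psi^*_{2^j\theta}\phi|^2\Big)^{1/2}\Big\|_{p'}\leq N\|\phi\|_{p'}.
\end{equation}

\textbf{Step 2}. Put $K_{r,t}=\psi_r\,t^kMR_t^n$. By Lemma \ref{resolvent}(i), for large $n$ the operators $R_t^n$ and $(R_r^*)^n$ map into Sobolev spaces of as high an order as we wish. So we may commute $A$ with $R_r$ and integrate by parts, which gives
$$
K_{r,t}=\Big(\frac rt\Big)^kR_r^n\,\big[t^{2k}A^kMR_t^n\big]=\Big(\frac tr\Big)^k\big[r^{2k}M^*(A^*)^k(R_r^*)^n\big]^*R_t^n.
$$
Both $A^kM$ and $M^*(A^*)^k$ have weight $4k$. By Lemma \ref{resolvent}(ii), the family
\begin{equation}\label{family}
\{\max(r/t,t/r)^kK_{r,t}:r,t>0\}
\end{equation}
is $\ell_2$-bounded.

\textbf{Step 3}. Let $f\in L_p$ and $\phi\in C_c^\infty$. Apply \eqref{calderon} to $f$ and then to $\phi$. Since $A^{-k}\psi_t=t^kR_t^n$,
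$$
|(A^{-k}f,M^*\phi)|\leq c_0^2\int_0^\infty\!\!\int_0^\infty|(K_{r,t}\psi_tf,\psi_r^*\phi)|\,\frac{dr}r\frac{dt}t.
$$
Write $t=2^j\theta$ with $\theta\in[1,2)$, and $r=\tau t$. For fixed $\theta$ and $\tau$, sum over $j$ using the Cauchy--Schwarz and H\"older inequalities, the $\ell_2$-boundedness of \eqref{family}, and \eqref{square}. The right side is at most
$$
N\int_0^\infty\min(\tau,1/\tau)^k\,\frac{d\tau}\tau\;\|f\|_p\|\phi\|_{p'}\leq N\|f\|_p\|\phi\|_{p'}.\qedhere
$$
\end{proof}

Now let $L^ku\in L_{p,\loc}$. By Theorem \ref{main thm 1}, $L^ju\in L_{p,\loc}$ for all $j\leq k$, and so $A^ku\in L_{p,\loc}(U)$. For $\zeta\in C_c^\infty(U)$ put $v=A^{-k}(\zeta A^ku)$. By Lemma \ref{maximal}, $Mv\in L_p$. In the interior of $\{\zeta=1\}$ we have $A^k(u-v)=0$, so $u-v$ is smooth there. Since $U$ and $\zeta$ are arbitrary, $Mu\in L_{p,\loc}(\cO)$. \qed

\end{document}
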